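\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Interacting dimers and Harnack curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Summary of results}

Let $p_{ij}$ be the total weight of the dimer configurations with height
change $(i,j)$ on a bipartite graph on the torus. Kenyon, Okounkov and
Sheffield \cite{KOS} proved that
\begin{equation}\label{intro}
 \sum_{i,j}(-1)^{ij+i+j}\,p_{ij}\,z^iw^j=0
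\end{equation}
is a Harnack curve. Kenyon and Okounkov \cite{KO} reproved this and obtained
the converse in the projective plane. The correspondence has since been
extended to all Newton polygons and made explicit \cite{GK,BCT}. All of this
work depends on \eqref{intro} being a determinant. If the dimers interact,
there is no determinant, although \eqref{intro} still makes sense.

We prove that \eqref{intro} remains a Harnack curve under every
\emph{ferromagnetic} interaction of the heights. This means that the weight of
a configuration with height function $h$ may be multiplied by
$$
 \exp\Big(-\sum J_{fg}\,\big(h(f)-h(g)\big)^2\Big)\,,\qquad J_{fg}\ge0\,.
$$
The pairs of faces $f,g$ are arbitrary, and so are the strengths $J_{fg}$. No
integrability, translation invariance or planarity of the interaction is
assumed. Planarity of the underlying graph can also be replaced by a condition
in homology. The precise statement is Theorem \ref{main}.

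Section \ref{sApp} contains three applications. First, the six-vertex model on
a torus, with arbitrary inhomogeneous weights and fields, gives a Harnack curve
whenever the anisotropy satisfies $\Delta\le0$ at each vertex. The statement
fails for every $\Delta>0$. The free fermion point is thus exactly the boundary
of the Harnack regime.

Second, consider dimers on a closed oriented surface of any genus, and record
the total weight of each homology class. Every two-dimensional slice of this
array on which the intersection form is nonzero gives a Harnack curve.

Third, the equation $\det\partial^2\sigma=\pi^2$ for the surface tension of
dimers is not expected to survive interactions, see \cite{Gi}. At weak
coupling, interacting dimers are understood through the renormalization group
analysis of Giuliani, Mastropietro and Toninelli \cite{GMT}. Our theorem gives
the inequality $\det\partial^2\sigma\ge\pi^2$ at every ferromagnetic coupling.

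The proof examines a worst possible counterexample. After Gaussian damping of
its coefficients, its curve is Harnack and has a node. The second derivatives
at the node, taken in all the fields at once, place the faces of the graph in a
space $\R^{2,N}$ with an indefinite metric. Extremality forces them to be the
vertices of a triangulated surface, on which only adjacent vertices interact.
The counterexample is then an ordinary dimer model on the dual of this
triangulation, which \cite{KOS} rules out.

\subsection{Acknowledgments}

The theorem of \cite{KOS} is an input to the proof, and several ideas are
borrowed. That ferromagnetic couplings preserve the location of zeros is the
theme of the Lee--Yang theory, see \cite{LS}. Our critical time is modeled on
the de Bruijn--Newman constant \cite{dB,Ne}. The surface in Section \ref{sGeo}
is modeled on the $t$-embeddings and origami maps of free dimers
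\cite{KLRR,CLR}, for which $N=2$. The rounding in Section \ref{sW} is a
standard device of discrete convexity \cite{Mu}. The representation of the
six-vertex model by interacting dimers is classical, see \cite{GMT} and the
references there.

\section{Background}

\subsection{Height models}

\subsubsection{}

The \emph{rank} $r$ will be $1$ or $2$. Rank one is needed to control the
points at infinity of the curves in rank two.

Let $H$ be a connected graph, possibly with loops and multiple edges, on which
$\Z^r$ acts. We assume that the action on vertices is free and that the
quotient graph is finite. The vertices of $H$ are called \emph{sites}. Each
edge $(f,g)$ carries an orientation and an integer $a_{fg}$, both invariant
under $\Z^r$. A \emph{height function} is an integer function $h$ on the sites,
taken modulo constants, such that
\begin{equation}\label{height}
 h(g)-h(f)\in\{a_{fg},a_{fg}+1\}\,,\qquad h(f+m)=h(f)+n\cdot m\,.
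\end{equation}
The first condition holds for all edges, and the second for all sites and all
$m\in\Z^r$. The vector $n=n(h)\in\Z^r$ is the \emph{slope} of $h$. The set
$\Omega$ of height functions is finite. We assume it is nonempty.

\subsubsection{}

Any pair of sites $\gamma=(f,g)$ defines a function $d_\gamma(h)=h(g)-h(f)$ on
$\Omega$, which depends only on the orbit of the pair. Real linear combinations
of these functions and constants are called \emph{affine}. The coordinates of
the slope are affine. A \emph{ferromagnetic energy} is a finite sum
\begin{equation}\label{energy}
 E=L+\sum_\gamma J_\gamma\,d_\gamma^2\,,\qquad L\text{ affine},\quad
 J_\gamma\ge0\,.
\end{equation}
Pairs with $J_\gamma>0$ are \emph{active}.

For a weight $\mu:\Omega\to\R_{\ge0}$, such as $e^{-E}$, put
\begin{equation}\label{Pmu}
 P_\mu(z)=\sum_{n\in\Z^r}\sgn(n)\,p_n\,z^n\,,\qquad p_n=\sum_{n(h)=n}\mu(h)\,.
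\end{equation}
Here $z\in(\C^*)^r$, and $\sgn(n)$ is $+1$ on $2\Z^r$ and $-1$ elsewhere. In
rank two this is \eqref{intro}. Translating all slopes by a fixed vector only
multiplies $P_\mu$ by a signed monomial and changes signs of the variables.

\subsubsection{}\label{sEss}

The clique complex of $H$ has a simplex for every set of mutually adjacent
sites. Place the sites in $\R^r$ in any $\Z^r$-equivariant way. An invariant
real $r$-cycle of the clique complex then has a signed volume per fundamental
domain. This volume does not depend on the placement, because all placements
give homotopic maps to $\R^r/\Z^r$. We call $H$ \emph{essential} if some
invariant $r$-cycle has nonzero volume.

In rank one this always holds: take a path from $f$ to $f+1$ and its
translates. In rank two it holds, for instance, if $H$ contains a periodic
triangulation of the plane.

\subsubsection{}\label{sDim}

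Let $G$ be a bipartite graph on the torus whose faces are discs, with a
reference matching. Take as sites the faces of its lift to the plane. Join two
sites whenever they meet at a vertex of $G$. A matching uses exactly one edge
at that vertex, so the height difference between two such faces is confined to
two consecutive values. With these constraints, $\Omega$ is the set of perfect
matchings of $G$, and the slope is the height change. The graph $H$ is
essential, as one sees by triangulating the polygon dual to each vertex. Edge
weights correspond to affine energies.

Suppose that $e,e'$ are opposite sides of a quadrilateral face. The height
difference between the two faces beyond them is $\pm(1_e-1_{e'})$ plus a
constant. Its square is $-2\cdot1_e1_{e'}$ plus an affine function. So the
usual plaquette interaction, a factor $e^\lambda$ for each pair of parallel
dimers, is ferromagnetic when $\lambda\ge0$.

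\subsection{Harnack curves}

\subsubsection{Definition and known facts}\label{sFacts}

Let $P$ be a real Laurent polynomial in two variables whose Newton polygon
$\cN$ has positive area. We call $P$ \emph{Harnack} if its amoeba has area
$\pi^2$ times the area of $\cN$. Equivalently, the Monge--Amp\`ere measure of
its Ronkin function is at most $\pi^{-2}$ times Lebesgue measure \cite{MR}. In
the second form, the condition is visibly closed among polynomials with polygon
$\cN$.

We call $P$ \emph{generic} if its curve is smooth in $(\C^*)^2$ and its
truncations to the sides of $\cN$ have simple roots. We use the following
facts.

\begin{enumerate}
\item[(H1)] The only singularities of a Harnack curve in $(\C^*)^2$ are
isolated real nodes. The number of nodes plus the number of compact ovals is
the number of interior lattice points of $\cN$ \cite[Theorem 1]{MR}.

\item[(H2)] A generic $P$ is Harnack if and only if its real curve has a certain
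isotopy type relative to the axes of the toric surface, with all intersections
with the axes real \cite{Mi,MR}. So generic Harnack polynomials with polygon
$\cN$ form an open set. They are dense among all Harnack polynomials with that
polygon \cite{KO}, \cite[Theorem 1]{Ol}.

\item[(H3)] If $P$ is generic and Harnack, all solutions of
$P=\partial P/\partial z_1=0$ in $(\C^*)^2$ are real
\cite[Lemmas 3 and 5]{Mi}.

\item[(H4)] Patchworking with the signs $\sgn(n)$ on a regular unimodular
triangulation of $\cN$ gives a Harnack curve \cite[Appendix]{Mi}.

\item[(H5)] For dimers with positive edge weights on a bipartite graph on the
torus, \eqref{intro} is Harnack whenever its polygon has positive area
\cite[Theorem 5.1]{KOS}.
\end{enumerate}

To treat both ranks together, we call a nonzero real Laurent polynomial in one
variable Harnack if its roots in $\C^*$ are real, and generic if they are
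simple.

\subsubsection{Perturbation of singular points}

\begin{Lemma}\label{lzero}
Let $P$ be Harnack, with a real singular point $u$ at which its Hessian is
definite. Then any Harnack polynomial close to $P$, with the same Newton
polytope, has a real zero close to $u$.
\end{Lemma}

\begin{proof}
In rank one this is clear. In rank two, $u$ is an isolated complex solution of
$P=\partial P/\partial z_1=0$. So the same system for a nearby polynomial has a
nearby solution. For a generic Harnack polynomial this solution is real by
(H3). The general case follows by density.
\end{proof}

The next fact is standard in the theory of hyperbolic polynomials.

\begin{Lemma}\label{lpui}
Let $\phi(x,\eps)$ be real analytic near the origin, and let $\phi(x,0)$ vanish
to order $m$ at $x=0$. Suppose that for all small real $\eps$ the $m$ nearby
zeros are real. Then $\partial_\eps\phi(x,0)$ vanishes to order at least $m-1$.
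\end{Lemma}

\begin{proof}
Let $c\,\eps^\alpha$ be the leading term of a Puiseux branch of zeros. Reality
for both signs of $\eps$ makes $ce^{\pi ik\alpha}$ real for all $k\in\Z$, so
$\alpha$ is an integer. Thus all $m$ zeros are $O(\eps)$. By Weierstrass
preparation, $\phi$ vanishes to total order $m$ at the origin.
\end{proof}

\subsubsection{Gaussian multipliers}\label{sGauss}

Fix a positive definite quadratic form $Q$ on $\R^r$. In rank two, take its
three coefficients linearly independent over the rationals. Then $Q$ agrees
with no affine function on four lattice points. So it induces a unimodular
triangulation of every lattice polygon. For $P=\sum c_nz^n$ put
$$
 P^\tau=\sum c_n\,e^{-\tau Q(n)}z^n\,.
$$
In logarithmic coordinates $B$ we have
$\partial_\tau P^\tau=-Q(\partial_B)P^\tau$.

\begin{Lemma}\label{lgauss}
If $P$ is Harnack, then $P^\tau$ is Harnack and generic for all $\tau>0$.
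\end{Lemma}

\begin{proof}
In rank one the roots stay real, because $e^{-\tau k^2}$ is a multiplier
sequence \cite{PS}. At a root of multiplicity $m\ge2$, the derivative
$\partial_\tau P^\tau$ vanishes to order exactly $m-2$. For $\tau>0$ this
contradicts Lemma \ref{lpui}.

In rank two, it follows that the side truncations have simple roots for
$\tau>0$. We claim that $P^{\tau_1}$ has no node if $P^\tau$ is Harnack for all
$\tau\le\tau_1$ close to $\tau_1$. Indeed, at a node, choose the overall sign so
that the Hessian is positive definite. Near the node we then have
$P^{\tau_1}\ge0$ and $Q(\partial_B)P^{\tau_1}>0$. So $P^{\tau_1-\eps}>0$ on a
fixed real neighborhood of the node, against Lemma \ref{lzero}.

By the claim and (H2), a generic Harnack polynomial stays Harnack for all
$\tau\ge0$. By density and closedness, so does every Harnack polynomial. The
claim then gives genericity for $\tau>0$.
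\end{proof}

\section{The maximality theorem}

\subsection{Statement}

\begin{Theorem}\label{main}
Let $H$ be essential and let $E$ be a ferromagnetic energy. If the slopes of the
height functions affinely span $\R^r$, then the polynomial \eqref{Pmu} with
$\mu=e^{-E}$ is Harnack.
\end{Theorem}

The proof occupies this section and the next. It is to be read twice: first
with $r=1$, and then with $r=2$, assuming the theorem in rank one.

\subsection{The space of weights}\label{sW}

We begin by enlarging the set of interactions. Call a pair $\gamma$
\emph{short} if $\max_Sd_\gamma-\min_Sd_\gamma\le2$ for some subset
$S\subset\Omega$ whose slopes affinely span $\R^r$. There are finitely many
orbits of short pairs, because $d_{f,g+m}=d_{fg}+n\cdot m$. Let $\Gamma$ consist
of these orbits and of those active in the given energy.

Let $\cE$ be the set of all energies \eqref{energy} with active pairs in
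$\Gamma$. It is a polyhedral cone in $\R^\Omega$. We consider weights up to a
positive factor, so they form a simplex. Let $\cM$ be the closure of
$\{e^{-E}:E\in\cE\}$ in this simplex. It is compact, and it is preserved by
multiplication by $e^{-E}$ for $E\in\cE$. From now on, $E$ denotes any element
of $\cE$.

\begin{Lemma}\label{lclos}
Let $\mu\in\cM$ have support $S$. Then there are $E_0,E_1\in\cE$ such that $S$
is the set of minimizers of $E_0$, and $\mu=e^{-E_1}$ on $S$.
\end{Lemma}

\begin{proof}
Write $\mu=\lim e^{-E^{(k)}}$, with all weights of total mass one. The
restriction of $\cE$ to $S$ is polyhedral, hence closed. This gives $E_1$. For
some $C$, all $E^{(k)}$ lie in the polyhedron
$$
 \{E\in\cE:\ E\ge0\text{ on }\Omega,\ E\le C\text{ on }S\}\,,
$$
and they tend to infinity off $S$. A polyhedron is the sum of a bounded set and
its recession cone. So this cone contains a function $E_0$ which vanishes on $S$
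and is positive elsewhere.
\end{proof}

Let $\bar h$ be a real function on the sites with integer slope $n$, whose
increments along edges lie in the intervals $[a_{fg},a_{fg}+1]$. Its
\emph{roundings}
$$
 h^\theta=\lfloor\bar h+\theta\rfloor\,,\qquad 0\le\theta<1\,,
$$
are height functions of slope $n$, and their average over $\theta$ is $\bar h$.
For each pair $\gamma$, the variable $d_\gamma(h^\theta)$ is supported on at most
two consecutive integers. Among integer variables with a given mean, such a
variable has the smallest second moment, and no other law attains it.

Consequently, if $\bar h=\sum\lambda_ih_i$ is a convex combination of height
functions with all $\lambda_i>0$ and with integer slope, then
\begin{equation}\label{round}
 \int_0^1E(h^\theta)\,d\theta\le\sum\lambda_iE(h_i)\,.
\end{equation}
Equality forces each active $d_\gamma$ to take at most two consecutive values on
the $h_i$.

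Apply \eqref{round} to the height functions of least energy with prescribed
slopes $n_i$. Whenever $n=\sum\lambda_in_i$ is a lattice point, we get
\begin{equation}\label{concave}
 p_n\ge|\Omega|^{-1}\prod p_{n_i}^{\lambda_i}\,.
\end{equation}
By continuity this holds for all $\mu\in\cM$. In particular, every lattice point
of the Newton polytope of $P_\mu$ carries a nonzero coefficient.

Given a support $S$, call a pair $\gamma$ \emph{rigid} if $d_\gamma$ is constant
on $S$. Call it \emph{tight} if $d_\gamma$ takes exactly two values on $S$ and
they are consecutive. Every edge of $H$ is rigid or tight.

\begin{Lemma}\label{lsupp}
In Lemma \ref{lclos}, suppose that the Newton polytope of $P_\mu$ has an
interior lattice point. Then:
\begin{enumerate}
\item[(a)] Every active pair of $E_0$ is rigid or tight.
\item[(b)] Suppose that $d_{fg}-d_{f'g'}$ is constant on $S$. Then
$\psi(g)-\psi(f)=\psi(g')-\psi(f')$ for every periodic real function $\psi$ on
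the sites which takes equal values on rigid pairs.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a convex combination $\bar h$ of all elements of $S$, with positive
coefficients, whose slope is the interior lattice point. Since $S$ minimizes
$E_0$, equality holds in \eqref{round} for $E_0$. This proves (a).

On a tight pair, the increment of $\bar h$ is not an integer. So for small
$\eps$ of either sign, the roundings of $\bar h+\eps\psi$ are height functions.
By (a), their average energy $E_0$ is an affine function of $\eps$. It is at
least $\min E_0$, with equality at $\eps=0$, and so it is constant. Hence almost
all of these roundings lie in $S$. Averaging, we find that any affine relation
valid on $S$ holds for $\bar h+\eps\psi$. This proves (b).
\end{proof}

\subsection{The critical time}

\begin{Lemma}\label{lline}
Let $r=2$, $\mu\in\cM$ and $\tau>0$. The truncation of $P_\mu^\tau$ to any
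lattice line, if nonzero, has simple real roots.
\end{Lemma}

\begin{proof}
Let the line be $n(h_0)+\Z v$, with $h_0\in\Omega$ and $v$ primitive. Choose a
basis $m_1,m_2$ of $\Z^2$ with $v\cdot m_1=1$ and $v\cdot m_2=0$. The slope of
$h$ lies on the line exactly when $h-h_0$ descends to $H/\Z m_2$. These
differences form a height model of rank one, and ferromagnetic energies restrict
to ferromagnetic energies. Along the line, $\sgn$ is either constant or
alternating.

By Theorem \ref{main} in rank one, the truncation of $P_\mu$ has real roots for
$\mu=e^{-E}$. By continuity, the same holds on $\cM$. Now apply Lemma
\ref{lgauss}.
\end{proof}

Let $T$ be the set of $\tau\ge0$ such that, for some $\mu\in\cM$, the polynomial
$P_\mu^\tau$ has a singular zero in $(\R^*)^r$. Multiplying $\mu$ by
$e^{B\cdot n}$ moves this zero to a point $u\in\{\pm1\}^r$. Since $\cM$ is
compact, $T$ is closed.

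\begin{Lemma}\label{lcrit}
The set $T$ is bounded. Put $\tau_*=\max(T\cup\{0\})$. Then $P_\mu^\tau$ is
Harnack for all $\tau\ge\tau_*$ and all $\mu\in\cM$ whose Newton polytope has
dimension $r$.
\end{Lemma}

\begin{proof}
Suppose that $\tau_k\to\infty$ in $T$, with weights $\mu_k$ and a fixed singular
point $u$. Normalize the numbers $p_ne^{-\tau_kQ(n)}$ to have maximum one, and
pass to a subsequential limit $c_n$ with support $A$. Singularity says that the
numbers $\sgn(n)u^nc_n$ are the coefficients of an affine dependence among the
points of $A$.

The convex hull of $A$ contains no lattice points other than its vertices.
Otherwise \eqref{concave} and the strict convexity of $Q$ would make a
normalized coefficient tend to infinity. In particular, the points of $A$ are
distinct modulo $2$. So a dependence is possible only if $r=2$ and $A$ is a
convex quadrilateral with one vertex in each parity class. The dependence among
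the vertices of a convex quadrilateral has two positive and two negative
coefficients. But the product of $\sgn(n)u^n$ over the four classes is $-1$.
This contradiction shows that $T$ is bounded.

Now fix $\mu$. For large $\tau$, the polynomial $P^\tau_\mu$ is Harnack. In rank
two this is (H4). In rank one it holds because the signs alternate and each
monomial dominates somewhere. For $\tau>\tau_*$, if $P_\mu^\tau$ is Harnack then
it is generic, by the definition of $T$ and, in rank two, by (H1) and Lemma
\ref{lline}. So the Harnack property is both open and closed on
$(\tau_*,\infty)$. It therefore holds on this interval, and at $\tau_*$.
\end{proof}

It remains to prove that $\tau_*=0$. Suppose that $\tau_*>0$. Fix a point
$u\in\{\pm1\}^r$ at which some $P_\mu^{\tau_*}$ is singular, and put
$$
 \Phi_\mu(B)=P_\mu^{\tau_*}(ue^B)\,.
$$
This depends linearly on $\mu$. Call $\mu\in\cM$ \emph{singular} if $\Phi_\mu$
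and its gradient vanish at $B=0$. Call it \emph{extremal} if, in addition, its
support has the least cardinality among singular weights. In Section \ref{sGeo}
we prove:

\begin{Proposition}\label{pfree}
An extremal weight is free. In rank one, this means that its slope is a constant
plus a sum of independent $0/1$ variables. In rank two, it means that its slope
is distributed, up to translation, as the height change of a dimer model with
positive edge weights on a bipartite graph on the torus.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be extremal. Its Newton polytope has dimension $r$, see Lemma
\ref{lnode} below. By Proposition \ref{pfree} and (H5), $P_\mu$ is Harnack. By
Lemma \ref{lgauss}, $P_\mu^{\tau_*}$ is then nonsingular, which is a
contradiction. So $\tau_*=0$, and the theorem follows from Lemma \ref{lcrit}.
\end{proof}

\section{The geometry of an extremal weight}\label{sGeo}

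Throughout this section $\mu$ is extremal, $S$ is its support, and $E_0,E_1$ are
as in Lemma \ref{lclos}.

\subsection{The quadratic form at the node}

\begin{Lemma}\label{lnode}
The Newton polytope of $P_\mu$ has dimension $r$ and has an interior lattice
point. The Hessian of $\Phi_\mu$ at $0$ is definite.
\end{Lemma}

\begin{proof}
In rank two, Lemma \ref{lline} shows that the polytope is not contained in a
line. The rest follows from Lemma \ref{lcrit} and (H1).

In rank one, a multiple root requires a Newton segment of length at least two.
We must exclude a root of multiplicity $m\ge3$. Some edge $(f,g)$ of $H$ is
tight. Put $y=d_{fg}-a_{fg}$, which takes the values $0$ and $1$. The weights
$(1+\eps y)\mu$ with $\eps>-1$ lie in $\cM$, and so does their limit $y\mu$. By
Lemmas \ref{lcrit} and \ref{lpui}, $\Phi_{y\mu}$ vanishes to order at least
$m-1\ge2$. So $y\mu$ is singular and has smaller support, which is impossible.
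\end{proof}

For a function $\phi$ on $S$, define
$$
 \nu(\phi)=\pm\sum_{h\in S}\mu(h)\,\sgn(n)\,u^n e^{-\tau_*Q(n)}\,\phi(h)\,,
 \qquad n=n(h)\,.
$$
Thus $\nu(e^{B\cdot n})=\pm\Phi_\mu(B)$. We choose the sign so that the form
$\nu\big((B\cdot n)^2\big)$ is positive definite.

\begin{Lemma}\label{lform}
\begin{enumerate}
\item[(a)] $\nu(L)=0$ for every affine $L$.
\item[(b)] $\nu(d_\gamma^2)\ge0$ for $\gamma\in\Gamma$, with equality if $\gamma$
is active in $E_1$.
\item[(c)] If $L$ is affine and $\nu(Ln)=0$, then $\nu(L^2)\le0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $e^{-\eps\phi}\mu\in\cM$ for small $\eps>0$. By Lemmas \ref{lcrit}
and \ref{lzero}, the function
$$
 \nu(e^{B\cdot n-\eps\phi})=\nu(e^{B\cdot n})-\eps\,\nu(\phi)
 +O(\eps|B|+\eps^2)
$$
has a real zero tending to $0$ with $\eps$. The first term on the right is
nonnegative near $0$. So $\nu(\phi)\ge0$. Taking $\phi=\pm L$ gives (a). Taking
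$\phi=d_\gamma^2$, and also $\phi=-d_\gamma^2$ when $\gamma$ is active in $E_1$,
gives (b).

For $L$ as in (c), we have
$$
 \nu(e^{B\cdot n-\eps L})=\tfrac12\nu\big((B\cdot n)^2\big)
 +\tfrac12\eps^2\nu(L^2)+O(|B|^3+\eps^3)\,.
$$
If $\nu(L^2)>0$, this has no real zero near $0$.
\end{proof}

Consider the bilinear form $\nu(LL')$ on affine functions. It is positive
definite on the span of the coordinates of $n$. By (c), it is negative
semidefinite on the orthogonal complement of this span. Dividing by the radical,
which contains the constants, we obtain a space $\R^r\oplus\R^N$ with quadratic
form $|X|^2-|Y|^2$.

Fix a site $f_0$, and let $\big(X(f),Y(f)\big)$ be the class of $d_{f_0f}$. Then
$Y$ is periodic, and $X$ is equivariant with respect to a lattice of
translations of $\R^r$. Put
\begin{equation}\label{interval}
 s(f,g)=|X(f)-X(g)|^2-|Y(f)-Y(g)|^2=\nu(d_{fg}^2)\,.
\end{equation}
The two sites of a rigid pair have the same image. For a tight pair, $d_{fg}^2$
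agrees on $S$ with an affine function, so $s(f,g)=0$.

\subsection{The complex of tight pairs}

Rigidity is an equivalence relation on sites. Let $K$ be the simplicial complex
whose vertices are the equivalence classes, and whose simplices are the sets of
pairwise tight classes. It is connected, because $H$ is. The slopes in $S$
affinely span $\R^r$, so $\Z^r$ acts freely on $K$. The quotient is finite,
because tight pairs are short. Adjacent vertices lie in different orbits,
because $s(f,f+m)>0$ for $m\ne0$.

Let $\{g_0,\dots,g_k\}$ be a simplex. Subtract a constant from $d_{g_0g_i}$ to get
a function $y_i:S\to\{0,1\}$. By tightness, $y_i-y_j$ is nonconstant and does not
take both of the values $\pm1$. After renumbering, we have
$y_1\ge\dots\ge y_k$. So the vector $y=(y_1,\dots,y_k)$ takes exactly $k+1$
values, and every function of $y$ is affine in $y$.

\begin{Lemma}\label{lsimp}
The vectors $\nu(y_in)\in\R^r$ are linearly independent. Equivalently, the points
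$X(g_0),\dots,X(g_k)$ are affinely independent. In particular, $k\le r$.
\end{Lemma}

\begin{proof}
Otherwise some nonconstant function $w$ of $y$ satisfies $\nu(wn)=0$. Adding a
constant, we may assume that $\min w=0$. Then $w$ is a limit of exponentials of
affine functions, so $w\mu\in\cM$. Since $\nu(w)=0$ and $\nu(wn)=0$, this weight is
singular. Its support is smaller than $S$, which is impossible.
\end{proof}

The next lemma is the main use of extremality.

\begin{Lemma}\label{lslide}
Let $\sigma$ be an $r$-simplex of $K$, and let $g$ be adjacent to a vertex $g_0$ of
$\sigma$. If $s(g,f)=0$ for all vertices $f$ of $\sigma$, then $g\in\sigma$.
\end{Lemma}

\begin{proof}
Let $y=(y_1,\dots,y_r)$ be as above, and let $y'$ be the $0/1$ function attached
to the pair $(g_0,g)$. The hypothesis and Lemma \ref{lform}(a) give
$\nu(y_iy')=0$ for all $i$. So $\nu$ vanishes on every function of $(y,y')$. Hence
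all the weights
$$
 \mu_{\xi,\lambda}=e^{\xi\cdot y+\lambda y'}\mu\in\cM\,,\qquad
 \xi\in\R^r,\ \lambda\in\R\,,
$$
satisfy $\Phi(0)=0$. Such a weight is singular exactly when the $r$ equations
$\nabla\Phi(0)=0$ hold. In that case it is extremal, with the same support $S$.

Let $I$ be the set of $\lambda$ for which some $\mu_{\xi,\lambda}$ is singular. It
contains $0$. It is open, because the Jacobian of the equations with respect to
$\xi$ is nondegenerate, by Lemma \ref{lsimp} applied to $\mu_{\xi,\lambda}$. Next,
any limit of singular weights supported on $S$ is singular, so by minimality it
is positive on all of $S$. The ratios
\begin{equation}\label{ratios}
 \mu_{\xi,\lambda}(h)/\mu_{\xi,\lambda}(h')\,,\qquad h,h'\in S\,,
\end{equation}
are therefore bounded over all singular members of the family. In particular,
$\xi$ stays bounded when $\lambda$ does, and so $I$ is closed. Thus $I=\R$.

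If $y(h)=y(h')$ and $y'(h)\ne y'(h')$, then \eqref{ratios} is unbounded as $\lambda$
runs over $\R$. So $y'$ is a function of $y$. For $r=2$, the nonconstant $0/1$
functions of $y$ are $y_1$, $y_2$, $y_1-y_2$ and their complements. For $r=1$,
they are $y_1$ and $1-y_1$. In every case there are distinct vertices $a,b$ of
$\sigma$ such that
$$
 d_{g_0g}-d_{ab}\ \text{ is constant on }S\,.
$$
Apply Lemma \ref{lsupp}(b), taking for $\psi$ the indicator of the orbit of $g_0$ in
$K$. Since $g$ lies in another orbit, we find that $a$ lies in the orbit of $g_0$.
Both belong to $\sigma$, so $a=g_0$. Then the pair $(b,g)$ is rigid, which means
that $g=b$.
\end{proof}

\subsection{The complex is a triangulation}

Extend $X$ and $Y$ affinely over the simplices of $K$. Define $s(p,q)$ for all points
$p,q\in K$ by the first formula in \eqref{interval}. The quadratic form vanishes
on the directions of each simplex. So $s(p,q)$ is an affine function of $p$ on
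each simplex, and likewise of $q$.

Two vertices in the closed star of a vertex form a short pair, so $s\ge0$ for them
by Lemma \ref{lform}(b). Since $s$ is affine in each argument, $s(p,q)\ge0$
whenever $p$ and $q$ lie in one closed star.

\begin{Proposition}\label{ptri}
The map $X:K\to\R^r$ is a homeomorphism.
\end{Proposition}

\begin{proof}
We first show that simplices at a vertex do not overlap:
\begin{quote}
$(*)$ Let $\sigma$ be an $r$-simplex, and let $\rho$ be a simplex having a vertex in
common with it. If $X(\sigma)$ contains the image of a relative interior point of
$\rho$, then $\rho\subset\sigma$.
\end{quote}
Let $X(p)=X(p')$, with $p\in\sigma$ and $p'$ in the relative interior of $\rho$. Since
$s(p,p')\ge0$, we also have $Y(p)=Y(p')$. So $s(p',q)=0$ for every $q\in\sigma$. The
function $s(\cdot,q)$ is affine and nonnegative on $\rho$, and therefore vanishes on
all of $\rho$. Lemma \ref{lslide} now puts every vertex of $\rho$ in $\sigma$.

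This is where we use that $H$ is essential. Push an invariant $r$-cycle of nonzero
volume forward to $K$. The image is nonzero, since the volume can be computed with
a placement of the sites that factors through $K$. Let $K_0$ be its support, and
let $g$ be a vertex of $K_0$.

Each $(r-1)$-simplex of $K_0$ lies in at least two $r$-simplices of $K_0$. By $(*)$,
their images lie on opposite sides of it. It follows that the images of the
$r$-simplices of $K_0$ at $g$ cover a neighborhood of $X(g)$. By $(*)$ again, every
simplex of $K$ at $g$ is a face of one of them. As $K$ is connected, $K=K_0$.

By $(*)$ and Lemma \ref{lsimp}, the simplices at $g$ span a complete fan at $X(g)$,
with distinct simplices giving disjoint open cones. So $X$ maps each open star
homeomorphically onto an open set. By equivariance, $X$ is proper. It is therefore
a covering of $\R^r$ by a connected space, and hence a homeomorphism.
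\end{proof}

We identify $K$ with $\R^r$ by means of $X$. The map $Y$ is an isometry on each
simplex, so it is $1$-Lipschitz. Thus $s(p,q)\ge0$ for all $p$ and $q$.

\begin{Lemma}\label{lnull}
If $f\ne g$ are vertices of $K$ with $s(f,g)=0$, then they are adjacent.
\end{Lemma}

\begin{proof}
The $1$-Lipschitz map $Y$ preserves the distance between $f$ and $g$. So it is an
affine isometry on the segment $[f,g]$. For every $q$, the function $s(\cdot,q)$ is
then affine and nonnegative on this segment.

Suppose that $f$ and $g$ are not adjacent. The segment leaves the open star of $f$ at
a point $p\ne g$. This point lies in the relative interior of a simplex $\rho$ of the
link of $f$. Let $\sigma$ be an $r$-simplex containing a piece of the segment just
beyond $p$. Then $\rho$ is a face of $\sigma$.

For $q\in\sigma$ we have $s(p,q)=0$. Since $p$ is interior to $[f,g]$, this gives
$s(f,q)=0$. Also, $f$ is adjacent to the vertices of $\rho$. By Lemma \ref{lslide},
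$f\in\sigma$. Now $p$ lies in the face $\rho$, and it is interior to a segment in
$\sigma$ with endpoint $f$. This forces $f\in\rho$, which is false.
\end{proof}

\subsection{Proof of Proposition \ref{pfree}}

The active pairs of $E_0$ are rigid or tight by Lemma \ref{lsupp}(a). The active
pairs of $E_1$ have $s=0$ by Lemma \ref{lform}(b), so they are rigid or tight by
Lemma \ref{lnull}.

Let $S'$ be the set of integer functions on the sites, modulo constants, which have
a slope and whose increments on rigid and tight pairs take only values that occur
on $S$. Then $S\subset S'\subset\Omega$. On $S'$, each active $d_\gamma$ takes at most two
values. So $E_0$ and $E_1$ agree on $S'$ with affine functions. Moreover, $S'$ is the
set of all height functions on the graph of edges of $K$.

In rank one, $K$ is a line. The increments along the edges of one period identify
$S'$ with the set of vertices of a cube. The minimizers $S$ of the affine function
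$E_0$ form a face. Each edge of $K$ is tight, so this face is the whole cube. Since
$E_1$ is affine, the increments are independent.

In rank two, $K/\Z^2$ is a triangulated torus. For an oriented edge, let
$\eta\in\{0,1\}$ be the increment of $h$ minus its smaller value. Reversing the edge
replaces $\eta$ by $1-\eta$. The sum of $\eta$ counterclockwise around a triangle does
not depend on $h$, and it is $1$ or $2$ because the edges are tight. Color the
triangle white in the first case and black in the second. Call a side of a white
triangle occupied if $\eta=1$, and a side of a black triangle occupied if $\eta=0$.
Then each triangle has exactly one occupied side.

Adjacent triangles of different colors agree on whether their common side is
occupied. For adjacent triangles of the same color, it is occupied for exactly one
of them. Take the dual graph of the triangulation. On each edge joining two
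triangles of the same color, insert a two-valent vertex of the other color. The
result is a bipartite graph $G$ on the torus. Its perfect matchings are in bijection
with $S'$, and under this bijection the slope is the height change, up to
translation. Affine functions of $h$ become affine functions of the edge indicators.

The matching polytope of a bipartite graph is defined by the equations at the
vertices and the nonnegativity of the edge variables. Every edge of $G$ is used by
some element of $S$. So the barycenter of $S$ lies in the relative interior of this
polytope. The affine function $E_0$ is minimal there, hence constant, and so $S=S'$.
Finally, $\mu=e^{-E_1}$ is proportional to a product of positive edge weights.
\qed

\section{Applications}\label{sApp}

\subsection{The six-vertex model}

Consider the square grid on an $M_1\times M_2$ torus. A six-vertex configuration is a
height function on the faces of its lift which increases by $0$ or $1$ with each step
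east or north. At a vertex, let $A,B,C,D$ be the heights in the southwest, southeast,
northeast and northwest faces. The six states and their weights are
$$
\begin{array}{c|cccccc}
 (B-A,\,D-A,\,C-A)&(0,0,0)&(1,1,2)&(1,0,1)&(0,1,1)&(1,1,1)&(0,0,1)\\ \hline
 \text{weight}&a_1&a_2&b_1&b_2&c_1&c_2
\end{array}
$$
The weights are positive and may vary arbitrarily from vertex to vertex. The
anisotropy at a vertex is
$$
 \Delta=\frac{a_1a_2+b_1b_2-c_1c_2}{2\sqrt{a_1a_2b_1b_2}}\,.
$$
Let $p_{ij}$ be the total weight of the configurations with height change $(i,j)$.

\begin{Theorem}\label{t6v}
If $\Delta\le0$ at every vertex, then \eqref{intro} is a Harnack curve. For every
$\Delta>0$, the conclusion fails for the homogeneous model on the $2\times2$ torus with
$a_1=a_2$, $b_1=b_2$ and $c_1=c_2$.
\end{Theorem}

\begin{proof}
Add a site at each vertex, and join it to the four surrounding faces. Require its
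height $O$ to satisfy
$$
 O-A,\quad O-B,\quad O-D,\quad C-O\ \in\{0,1\}\,.
$$
The resulting graph triangulates the plane, so it is essential. In the first state,
$O-A=0$. In the next four, $O-A=1$. In the last, both values are allowed. Give the
vertex the weight
$$
 x^{O-A}\exp\big(-J(C-A-1)^2-J(B-D)^2\big)
$$
and sum over $O$. This gives six-vertex weights with
$$
 a_1a_2:b_1b_2:c_1c_2=e^{-2J}:xe^{-2J}:(1+x)\,.
$$
As $x>0$ and $J\ge0$ vary, we get all proportions with $\Delta\le0$. Each of the affine
functions $C-A-1$, $B-D$ and $B+D-A-C$ takes the values $\pm1$ on one pair of states
and vanishes on the other four. So affine terms adjust $a_1/a_2$, $b_1/b_2$ and
$c_1/c_2$ freely, and Theorem \ref{main} applies.

On the $2\times2$ torus with weights $a,b,c$, the $18$ configurations give
$$
 p_{00}=p_{22}=a^4\,,\qquad p_{20}=p_{02}=b^4\,,\qquad p_{11}=4a^2b^2+2c^4\,,
$$
and the other four coefficients equal $2a^2b^2$. Let $P$ be the polynomial in
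\eqref{intro}. The inequality $t+t^{-1}\ge2$ gives, for $z,w<0$,
$$
 \frac{P(z,w)}{zw}\ge2(a^2+b^2)^2-2c^4\,.
$$
If $\Delta>0$, the curve therefore misses this quadrant. But a Harnack curve whose
polygon contains all four parity classes meets all four quadrants
\cite[Lemma 11]{Mi}.
\end{proof}

Here is a consequence that can be stated without curves.

\begin{Corollary}
Let $M_1,M_2$ be even. Suppose that $a_1=a_2$, $b_1=b_2$, $c_1=c_2$ and $\Delta\le0$ at
each vertex. Then the centered height change $W=(i-M_1/2,\,j-M_2/2)$ has both
coordinates even with probability at least $1/2$.
\end{Corollary}

\begin{proof}
Let $q_W$ be the distribution of $W$, and put $P=\sum\sgn(W)\,q_Wz^W$. This polynomial
is Harnack, and $q_W=q_{-W}$. For $\tau>0$, the polynomial $P^\tau$ is generic. So the
complement of its amoeba has a component of order $0$ \cite[Corollary 10]{Mi}. This
component is convex and centrally symmetric, so it contains the origin.

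Thus $P^\tau$ has no zeros on the unit torus. It is real there, with mean $q_0>0$.
Hence $P^\tau(1,1)>0$. Letting $\tau\to0$ gives
$2\,\mathrm{Prob}(W\in2\Z^2)-1\ge0$.
\end{proof}

On the homogeneous $2\times2$ torus, equality holds at $\Delta=0$.

\subsection{Dimers on surfaces of higher genus}

Let $G$ be a bipartite graph with positive edge weights on a closed oriented surface
$\Sigma$, with all faces discs. Orient its edges from black to white, and fix a
matching $M_0$. For $c\in H_1(\Sigma,\Z)$, let $Z(c)$ be the total weight of the
matchings $M$ with $[M-M_0]=c$.

\begin{Theorem}
Let $\alpha,\beta$ be a basis of a primitive sublattice of $H_1(\Sigma,\Z)$, with
intersection number $\alpha\cdot\beta\ne0$. Then for every $c$, the polynomial
$$
 \sum_{i,j}(-1)^{ij+i+j}\,Z(c+i\alpha+j\beta)\,z^iw^j
$$
is Harnack whenever its Newton polygon has positive area.
\end{Theorem}

\begin{proof}
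Changing $M_0$ and translating $(i,j)$, we may assume that $c=0$. The intersection
form is unimodular, so $\gamma\mapsto(\gamma\cdot\alpha,\gamma\cdot\beta)$ maps
$H_1(\Sigma,\Z)$ onto $\Z^2$. This defines a connected $\Z^2$-cover of $\Sigma$. Build
$H$ from the faces of the cover as in Section \ref{sDim}.

The height function of $M$ relative to $M_0$ is single-valued on the cover exactly
when $[M-M_0]=i\alpha+j\beta$ for some $i,j$. Its slope is then $(i,j)$. Triangulating
the polygons dual to the vertices of $G$ gives an invariant $2$-cycle. Its area is the
degree of the associated map $\Sigma\to\R^2/\Z^2$, which is $\pm\alpha\cdot\beta$. So $H$
is essential, and Theorem \ref{main} applies.
\end{proof}

The same proof allows ferromagnetic interactions between the faces of the cover.

\subsection{Surface tension}

Take an essential model of rank two with a ferromagnetic energy, written as in
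\eqref{energy} in terms of specified pairs of sites. Restrict the action to
$(N\Z)^2$, and take as energy the sum of the $N^2$ translates of this expression. Let
$p_n^{(N)}$ be the resulting weights of the slopes, and put
$$
 F_N(B)=N^{-2}\log\sum_np_n^{(N)}e^{NB\cdot n}\,.
$$
These functions are convex, uniformly Lipschitz and locally bounded. Let $F$ be any
subsequential limit. Its Legendre transform $\sigma$ is the surface tension.

\begin{Corollary}
In the sense of Monge--Amp\`ere measures, $\det\partial^2F\le\pi^{-2}$. In the interior
of the set of admissible slopes, $\det\partial^2\sigma\ge\pi^2$.
\end{Corollary}

\begin{proof}
Let $R_N$ be the Ronkin function of the polynomial \eqref{Pmu} of the $N$th model. This
polynomial has degree $O(N)$ in each variable. Mahler's inequality \cite{Ma} bounds
each of its coefficients by $e^{O(N)}$ times its Mahler measure. Together with the
triangle inequality, this gives
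$$
 F_N(B)=N^{-2}R_N(NB)+O(1/N)\,.
$$
By Theorem \ref{main}, the Monge--Amp\`ere measure of $R_N$ is at most $\pi^{-2}$ times
Lebesgue measure. (It is zero if the polygon is degenerate.) This bound is unchanged
by the rescaling, and it passes to locally uniform limits. That proves the first
claim.

A Borel set $U$ of interior slopes is contained in $\partial F(\partial\sigma(U))$, where
$\partial$ denotes the subdifferential. Hence $|U|\le\pi^{-2}|\partial\sigma(U)|$, which
is the second claim.
\end{proof}

The constant is sharp, since free dimers give equality in the liquid phase
\cite{KOS}.

\begin{thebibliography}{KLRR}

\bibitem[BCT]{BCT} C.~Boutillier, D.~Cimasoni, B.~de Tili\`ere,
\emph{Minimal bipartite dimers and higher genus Harnack curves},
arXiv:2112.12622.

\bibitem[dB]{dB} N.~G.~de Bruijn, \emph{The roots of trigonometric integrals},
Duke Math.~J. \textbf{17} (1950).

\bibitem[CLR]{CLR} D.~Chelkak, B.~Laslier, M.~Russkikh, \emph{Bipartite dimer
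model: perfect $t$-embeddings and Lorentz-minimal surfaces}, arXiv:2109.06272.

\bibitem[Gi]{Gi} A.~Giuliani, \emph{Scaling limits and universality of Ising
and dimer models}, arXiv:2110.09372.

\bibitem[GMT]{GMT} A.~Giuliani, V.~Mastropietro, F.~L.~Toninelli,
\emph{Non-integrable dimers: universal fluctuations of tilted height profiles},
Comm.\ Math.\ Phys. \textbf{377} (2020).

\bibitem[GK]{GK} A.~Goncharov, R.~Kenyon, \emph{Dimers and cluster integrable
systems}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er. \textbf{46} (2013).

\bibitem[KLRR]{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, M.~Russkikh,
\emph{Dimers and circle patterns}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.
\textbf{55} (2022).

\bibitem[KO]{KO} R.~Kenyon, A.~Okounkov, \emph{Planar dimers and Harnack
curves}, Duke Math.~J. \textbf{131} (2006).

\bibitem[KOS]{KOS} R.~Kenyon, A.~Okounkov, S.~Sheffield, \emph{Dimers and
amoebae}, Ann.\ of Math. \textbf{163} (2006).

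\bibitem[LS]{LS} E.~Lieb, A.~Sokal, \emph{A general Lee--Yang theorem for
one-component and multicomponent ferromagnets}, Comm.\ Math.\ Phys.
\textbf{80} (1981).

\bibitem[Ma]{Ma} K.~Mahler, \emph{On some inequalities for polynomials in
several variables}, J.~London Math.\ Soc. \textbf{37} (1962).

\bibitem[Mi]{Mi} G.~Mikhalkin, \emph{Real algebraic curves, the moment map and
amoebas}, Ann.\ of Math. \textbf{151} (2000).

\bibitem[MR]{MR} G.~Mikhalkin, H.~Rullg{\aa}rd, \emph{Amoebas of maximal area},
Int.\ Math.\ Res.\ Not. (2001), arXiv:math/0010087.

\bibitem[Mu]{Mu} K.~Murota, \emph{Discrete convex analysis}, SIAM, 2003.

\bibitem[Ne]{Ne} C.~Newman, \emph{Fourier transforms with only real zeros},
Proc.\ Amer.\ Math.\ Soc. \textbf{61} (1976).

\bibitem[Ol]{Ol} J.~A.~Olarte, \emph{The moduli space of Harnack curves in
toric surfaces}, arXiv:1706.02399.

\bibitem[PS]{PS} G.~P\'olya, I.~Schur, \emph{\"Uber zwei Arten von
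Faktorenfolgen in der Theorie der algebraischen Gleichungen}, J.~Reine Angew.\
Math. \textbf{144} (1914).

\end{thebibliography}

\end{document}
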